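\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}
\renewcommand{\theequation}{e\,\arabic{section}.\arabic{equation}}

\renewcommand{\phi}{\varphi}
\newcommand{\CA}{$C^*$-algebra}
\newcommand{\CAs}{$C^*$-algebras}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dt}{\delta}
\newcommand{\ol}{\overline}
\newcommand{\tA}{\widetilde A}
\newcommand{\QT}{{\rm QT}}
\newcommand{\TQT}{\widetilde{\rm QT}}
\newcommand{\Ped}{{\rm Ped}}
\newcommand{\Her}{{\rm Her}}
\newcommand{\Cu}{{\rm Cu}}
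\newcommand{\Aff}{{\rm Aff}}
\newcommand{\LAff}{{\rm LAff}}
\newcommand{\rk}{\operatorname{rk}}

\title{Generic Ranks, Divisibility and Real Rank Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a \CA\ without nonzero finite-dimensional representations, and let
$J_A$ be the trace kernel ideal defined by its bounded 2-quasitraces.
We prove that the following are equivalent:

\quad(1) $l^\infty(A)/J_A$ has real rank zero.

\quad(2) $l^\infty(A)/J_A$ has stable rank one.

\quad(3) $l^\infty(A)/J_A$ has finite real rank.

\quad(4) $A$ is tracially almost divisible.

\quad(5) $A$ has a uniform tracial version of Glimm halving.

They hold whenever $A$ has finite real rank or finite stable rank, or is unital
with finite radius of comparison. For algebraically simple separable algebras,
this removes exactness from a theorem of X.~Fu, and we add tracial strict
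comparison and hereditary surjectivity of the rank map to his list of
equivalent properties.

As a consequence, a simple separable non-elementary \CA\ with a nonzero densely
defined 2-quasitrace and with $m$-comparison is pure and has stable rank one,
whether or not its quasitraces are traces. A simple separable unital
non-elementary nuclear \CA\ with a trace has uniform property $\Gamma$ as soon
as its real rank, stable rank or radius of comparison is finite.
\end{abstract}

\section{Introduction}

Real rank zero of the algebra $l^\infty(A)/J_A$, where $J_A$ is the trace kernel
ideal, has become a basic regularity property of a finite \CA\ $A$. It appeared
in the work of Fu and Lin \cite{FL} on tracial approximate oscillation zero. For
simple separable algebras, Fu \cite{Fu25} derived it from stable rank one.
Vaccaro \cite{Vac} then used it to obtain Winter's tracial almost divisibility
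\cite{W12} and, under a local approximation hypothesis, uniform property
$\Gamma$. For simple separable unital non-elementary nuclear algebras it is now
known to imply uniform property $\Gamma$ \cite{OAI1}; see also \cite{EHSSTW}.
By Toms' example \cite{Toms26}, it is not automatic.

In \cite[Theorem 1.1]{Fu26}, Fu proved that eight regularity properties,
including this one, coincide for algebraically simple separable \emph{exact}
\CAs. Exactness enters through the Cuntz--Pedersen theory \cite{CP}, which needs
linear traces. The same theory underlies Thiel's recent theorem \cite{T26} that
ranks are dense on the trace space of a simple non-elementary \CA, and hence
that strict comparison \emph{by traces} implies pureness. The restriction to
traces matters, because a 2-quasitrace which is not a trace has now been
constructed \cite{OAI2}.

We remove exactness from Fu's theorem. We also show that the same regularity
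follows from conditions that look much weaker: it is enough that the real rank,
the stable rank or the radius of comparison be \emph{finite}. The definitions
are collected in Section 2.

\begin{thm}\label{main}
Let $A$ be an algebraically simple separable non-elementary \CA\ with
$\TQT(A)\neq\{0\}$. The following are equivalent:

\quad$(1)$ The rank map $\Gamma:\Cu(A)\to\LAff_+(\TQT(A))$ is hereditary dense.

\quad$(2)$ $A$ has tracial approximate oscillation zero.

\quad$(3)$ $l^\infty(A)/J_A$ has real rank zero.

\quad$(4)$ $A$ is tracially diagonally divisible.

\quad$(5)$ $A$ has Property (TM).

\quad$(6)$ $A$ is tracially almost divisible.

\quad$(7)$ $A$ is tracially $m$-almost divisible for some $m\ge0$.

\quad$(8)$ $A$ is weakly tracially diagonally divisible.

\quad$(9)$ $A$ has uniform tracial halving (Definition \ref{Dhalf}).

\quad$(10)$ $l^\infty(A)/J_A$ has finite real rank.

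\quad$(11)$ $l^\infty(A)/J_A$ has stable rank one.

\quad$(12)$ $l^\infty(A)/J_A$ has finite stable rank.

\quad$(13)$ $A$ has tracial strict comparison (Definition \ref{Dcomp}).

\quad$(14)$ $A$ has tracially bounded comparison (Definition \ref{Dcomp}).

\quad$(15)$ $\Gamma$ is hereditary surjective.

All of them hold if $A$ has finite real rank, finite stable rank or
$m$-comparison for some $m$, or if $A$ is unital and has finite radius of
comparison.
\end{thm}

Properties (1)--(8) are those of \cite{Fu26}. The core of the theorem needs
neither simplicity nor separability.

\begin{thm}\label{general}
Let $A$ be a \CA\ with $\QT(A)\neq\emptyset$ and without nonzero
finite-dimensional representations. The following are equivalent:

\quad{\rm(a)} $l^\infty(A)/J_A$ has real rank zero.

\quad{\rm(b)} $l^\infty(A)/J_A$ has finite real rank.

\quad{\rm(c)} $l^\infty(A)/J_A$ has stable rank one.

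\quad{\rm(d)} $l^\infty(A)/J_A$ has finite stable rank.

\quad{\rm(e)} Every positive contraction in a matrix algebra over $A$ is
tracially diagonally divisible.

\quad{\rm(f)} $A$ is tracially almost divisible.

\quad{\rm(g)} $A$ is tracially $m$-almost divisible for some $m\ge0$.

\quad{\rm(h)} $A$ has uniform tracial halving.

\quad{\rm(i)} The elements $x\in\tA_{sa}$ with $d_\tau(x^2)=1$ for all
$\tau\in\QT(\tA)$ are norm dense in $\tA_{sa}$.

All of them hold if $A$ has finite real rank or finite stable rank, or if $A$
is unital and has finite radius of comparison.
\end{thm}

In particular, the real rank of $l^\infty(A)/J_A$ is $0$ or $\infty$, and its
stable rank is $1$ or $\infty$. The infinite values occur, and
finite-dimensional representations cannot be allowed (Remark \ref{sharp}).

Several related results are known. For simple separable algebras, stable rank
one implies (15), and (15) implies (2) \cite{Fu25}. Real rank zero of
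quasitracial quotients is obtained in \cite{Fu26b}, without simplicity, from
$m$-almost divisibility of the Cuntz semigroup. In \cite{EHSSTW}, real rank zero
and stable rank one of the tracial ultrapower are derived from strict comparison
by bounded traces and an almost divisible unit. Tracial strict comparison was
proved in \cite[Corollary 10.13]{Fu26} under stable rank one and locally finite
nuclear dimension. Vaccaro \cite{Vac} and Kessinger--Toms \cite{KT} obtain real
rank zero from concrete building blocks with controlled dimension growth,
subquadratic in the case of \cite{KT}. To our knowledge, no earlier result starts
from an arbitrary finite value of the real rank, stable rank or radius of
comparison of an abstract \CA.

There are three applications. First, all ranks occur in an algebraically simple
separable non-elementary \CA\ of finite real rank or finite stable rank
(Corollary \ref{allranks}). Stable rank one was treated in \cite{T20,APRT}.
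Second, for simple separable non-elementary algebras with quasitraces,
$m$-comparison implies pureness and stable rank one (Corollary \ref{pure}). This
extends the pureness theorem of \cite{T26} for such algebras from traces to
2-quasitraces. It also removes, for these algebras, the divisibility hypothesis
from the theorem that simple $(m,n)$-pure algebras are pure \cite{APRT2}. Third,
each of the three finiteness conditions gives uniform property $\Gamma$ in the
simple nuclear case (Corollary \ref{gamma}).

The proof is a general position argument. It is modelled on the classical use of
Schur complements to show that the matrices of corank $r$ have codimension $r^2$,
a quadratic count which also appears in \cite{Toms26,KT}. Suppose that $x$ has a
kernel of size $\gamma$ at an extreme quasitrace. Near this quasitrace, the Schur
complement of $x$ is an $n\times n$ array of blocks of size about $\gamma/n$,
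and these $n^2$ blocks can be perturbed independently. About $kn/\gamma$ of them
suffice to assemble a $k$-tuple of elements of $A$. If the real rank is less
than $k$, a small perturbation makes this tuple non-degenerate. So the rank of
$x$ can be raised, on a fixed neighbourhood of the quasitrace, by an amount that
depends only on $\gamma$ and $k$. Baire's theorem then replaces any gluing over
the quasitrace simplex. The argument uses rank inequalities rather than
linearity of quasitraces.

The paper is arranged as follows. Section 2 contains definitions and rank
estimates. Section 3 introduces tracial non-degeneracy and derives it from
halving, from finite real rank and from bounded comparison. Section 4 shows that
it forces generic elements to have maximal rank. Section 5 deduces real rank
zero, stable rank one and divisibility. Section 6 treats comparison and the rank
map. Section 7 assembles the proofs of the two theorems, and Section 8 gives the
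applications.

\section{Preliminaries}

\begin{nota}
We write $A_+^1$ for the positive contractions of $A$, $\Her(a)$ for $\ol{aAa}$,
$\Ped(A)$ for the Pedersen ideal and $\K$ for the compact operators. The algebra
$\tA$ is $A$ with a new unit adjoined, even when $A$ is unital. Cuntz
subequivalence is denoted by $\lesssim$. For positive elements, $a\lhd b$ means
$ab=a$. For $s>0$, the function $f_s$ is $0$ on $(-\infty,s]$, is $1$ on
$[2s,\infty)$ and is linear in between. Thus $f_{2s}(a)\lhd f_s(a)$.

The real rank of $A$ is less than $k$ if every $k$-tuple in $\tA_{sa}$ can be
approximated by a self-adjoint tuple $(h_j)$ with $\sum_jh_j^2$ invertible.
Finite stable rank implies finite real rank \cite[Proposition 1.2]{BP}.
\end{nota}

\begin{df}
Quasitrace will always mean 2-quasitrace; see \cite{BH,Haa} for the basic facts.
Quasitraces are extended to matrices without normalization. Let $\QT(A)$ be the
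set of quasitraces of norm one on $A$. Restriction identifies the compact convex
set $\QT(\tA)$ with the set of quasitraces of norm at most one on $A$. The zero
quasitrace corresponds to the character $\chi:\tA\to\C$. If $A$ is separable,
then $\QT(\tA)$ is metrizable.

Put $\|x\|_{2,\tau}=\tau(x^*x)^{1/2}$ and
$\|x\|_2=\sup\{\|x\|_{2,\tau}:\tau\in\QT(\tA)\}$. By \cite[Lemma 3.5]{Haa},
\begin{equation}\label{tri}
\|x+y\|_{2,\tau}^{2/3}\le\|x\|_{2,\tau}^{2/3}+\|y\|_{2,\tau}^{2/3}.
\end{equation}
Let $J_A=\{\{x_i\}\in l^\infty(A):\|x_i\|_2\to0\}$. We abbreviate
$l^\infty(A)/J_A$ to $Q_A$.
\end{df}

\begin{nota}\label{Nsimple}
Suppose that $A$ is separable and algebraically simple. Let
$P=\Ped(A\otimes\K)$, and let $\TQT(A)$ be the cone of quasitraces on $P$, with
the topology of pointwise convergence. Assume that $\TQT(A)\ne\{0\}$, and let
$T$ be the closure of $\QT(A)$ in this cone. We use the following facts from
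\cite[Propositions 2.9 and 2.10]{FL}. The set $T$ is compact and does not contain
$0$. Every nonzero $\tau\in\TQT(A)$ is a multiple of an element of $\QT(A)$. For
$a\in P_+$, the function $\tau\mapsto d_\tau(a)$ is bounded on $T$. Moreover,
$\Her(a)\subset P$ for $a\in P_+$ \cite[5.6]{Ped}, and simplicity gives
$\min_{\tau\in T}\tau(a)>0$ if $a\neq0$. For $x\in P$ we put
$\|x\|_2=\sup_{\tau\in T}\|x\|_{2,\tau}$, which is consistent with the previous
definition.
\end{nota}

For a positive element $a$, let $d_\tau(a)=\sup_{s>0}\tau(f_s(a))$. For a
rectangular matrix $x$ over $\tA$, or for $x\in A\otimes\K$, put
\[
\rk_\tau(x)=d_\tau(x^*x).
\]
We omit $\tau$ in statements that hold for all $\tau$ under consideration. The
usual properties of Cuntz comparison give
\[
\rk x=\rk x^*,\qquad \rk(xy)\le\min\{\rk x,\rk y\},\qquad
\rk(x+y)\le\rk x+\rk y,
\]
and $\rk$ is additive on direct sums and on orthogonal positive elements.

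\begin{lem}\label{rank}
The following hold, where $d(b)$ is assumed finite in {\rm(3)} and {\rm(4)}.

{\rm(1)} If $\|x-y\|<s$, then
$\rk_\tau(y)\ge d_\tau((|x|-s)_+)\ge\tau(f_s(|x|))$. Hence
$(x,\tau)\mapsto\rk_\tau(x)$ is lower semicontinuous.

{\rm(2)} For $s>0$, put $w=xf_s(|x|)$. Then $\|x-w\|\le2s$ and
$\rk_\tau(w)\le\|x\|_{2,\tau}^2/s^2$.

{\rm(3)} If $g\in\Her(b)_+^1$ and $g'\lhd g$, then
$d(b)-d(g)\le\rk((1-g)b)\le d(b)-d(g')$.

{\rm(4)} If $x^*x,\,yy^*\in\Her(b)$, then $\rk(xy)\ge\rk x+\rk y-d(b)$.
\end{lem}

\begin{proof}
(1) Choose $\|x-y\|<s'<s$ and a continuous $g$ with values in $[0,1]$ which is
$0$ on $[0,s']$ and $1$ on $[s,\infty)$. Put $t=g(|x|)|x|^{-2}x^*$ and
$h=(|x|-s)_+$. Then $\|t(y-x)\|<1$ and $(1+t(y-x))h=tyh$. So $\rk h\le\rk y$.

(2) This is Chebyshev's inequality for the spectral measure of $|x|$.

(3) The first inequality follows from $b=gb+(1-g)b$. For the second, $g'$ and
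$(1-g)b^2(1-g)$ are orthogonal elements of $\Her(b)$.

(4) The element $g=f_s(|x|)$ lies in $\Her(b)$ and is a left multiple of $x$.
By (3),
\[
\rk(xy)\ge\rk(gy)\ge\rk y-\rk((1-g)b)\ge\rk y-d(b)+d(f_{2s}(|x|)).
\]
Let $s\to0$.
\end{proof}

We use Dini's theorem in the following form. If an increasing sequence of lower
semicontinuous functions on a compact space has a limit which strictly exceeds a
continuous function $h$ at every point, then some term strictly exceeds $h$ at
every point.

\begin{df}[\cite{W12,FL,Fu26}]
A positive contraction $a$ is \emph{tracially diagonally divisible} if, for all
$n\in\N$ and $\ep>0$, some c.p.c.\ order zero map $\phi:M_n\to\Her(a)$ satisfies
$\|\phi(1_n)-a\|_2<\ep$. The algebra $A$ is \emph{tracially $m$-almost
divisible} if, for every positive contraction $a$ in a matrix algebra over $A$
and all $n,\ep$, some such $\phi$ satisfies
$\tau(\phi(1_n))\ge\tau(a)/(m+1)-\ep$ on $\QT(A)$. The case $m=0$ is
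\emph{tracial almost divisibility}.

In the setting of Notation \ref{Nsimple}, $A$ is \emph{tracially diagonally
divisible} if all $a\in P_+^1$ are. Replacing the estimate by
$\sup_{\tau\in T}|\tau(\phi(1_n))-\tau(a)|<\ep$ defines \emph{weak tracial
diagonal divisibility}. Replacing it by $\|\phi(1_n)a-a\|_2<\ep$ defines
\emph{Property (TM)}. Put
$\omega(c)=\inf_{s>0}\sup_{\tau\in T}(d_\tau(c)-\tau(f_s(c)))$. Then $A$ has
\emph{tracial approximate oscillation zero} if every $a\in P_+$ is a
$\|\cdot\|_2$-limit of elements $c_i\in\Her(a)_+$ with $\|c_i\|\le\|a\|$ and
$\omega(c_i)\to0$.
\end{df}

\begin{df}\label{Dhalf}
We say that $A$ has \emph{uniform tracial halving} if there is $c>0$ with the
following property. For all $a\in A_+^1$ and $\ep>0$ there is a contraction
$x\in\Her(a)$ such that
\[
x^2=0\quad\text{and}\quad\tau(x^*x)\ge c\,\tau(a)-\ep
\quad\text{for all }\tau\in\QT(A).
\]
\end{df}

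If $\phi:M_2\to\Her(a)$ is c.p.c.\ order zero, then $x=\phi^{1/2}(e_{1,2})$
satisfies $x^2=0$ and $\tau(x^*x)=\tau(\phi(1_2))/2$; see \cite{WZ} for the
functional calculus. So tracial $m$-almost divisibility implies uniform tracial
halving. If $A$ is unital, simple and non-elementary, Glimm's lemma provides a
constant $c$ for each separate $a$. The content of the definition is that one
constant works for all $a$.

\begin{df}[\cite{Fu25,Fu26}]
In the setting of Notation \ref{Nsimple}, let $\Aff_+(\TQT(A))$ consist of $0$
and the continuous, additive, positively homogeneous real functions on $\TQT(A)$
that are strictly positive away from $0$. Let $\LAff_+(\TQT(A))$ consist of the
suprema of increasing sequences of such functions. The rank map is
$\Gamma([a])(\tau)=d_\tau(a)$.

It is \emph{hereditary surjective} if, whenever $a\in(A\otimes\K)_+$,
$h\in\LAff_+(\TQT(A))$ and $h<d(a)$ on $T$, there is $b\lesssim a$ with $d(b)=h$.
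It is \emph{hereditary dense} if this holds with $|d(b)-h|<\ep$ on $T$, for every
$\ep>0$, for those $h$ of the form $h(\tau)=\sum_{i=1}^\infty\tau(e_i)$ with
$e_i\in P_+$.
\end{df}

\begin{df}\label{Dcomp}
Write $a\lesssim_2b$ if $\inf_r\|a-r^*br\|_2=0$. Here $r$ ranges over rectangular
matrices over $A$ when $a,b$ are positive matrices over $A$, and over
$A\otimes\K$ when $a,b\in P_+$. The two readings agree, by compression of $r$.
Note that $a\lesssim b$ implies $a\lesssim_2b$, because the approximants
$r^*br$ can be chosen in $\Her(a)$.

(1) In the setting of Notation \ref{Nsimple}, $A$ has \emph{tracial strict
comparison} if $a\lesssim_2b$ whenever $a,b\in P_+$ and $d(a)<d(b)$ on $\QT(A)$.

(2) A \CA\ $A$ has \emph{tracially bounded comparison} if there are $m\ge0$ and
$R>0$ such that $a\lesssim_2b_0\oplus\dots\oplus b_m$ whenever $a\in A_+$ and
$b_0,\dots,b_m$ are positive matrices over $A$ with $d(b_i)\ge R$ on $\QT(A)$.

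(3) A simple \CA\ with $\TQT(A)\ne\{0\}$ has \emph{$m$-comparison} (cf.\
\cite{W12}) if $a\lesssim b_0\oplus\dots\oplus b_m$ whenever
$a,b_i\in(A\otimes\K)_+$ and $d_\tau(a)<d_\tau(b_i)$ for all $i$ and all nonzero
$\tau\in\TQT(A)$. The case $m=0$ is \emph{strict comparison}.

(4) A unital $A$ has \emph{finite radius of comparison} if there is $r\geq0$ such
that $a\lesssim b$ for all positive matrices $a,b$ over $A$ with $d(a)+r<d(b)$
on $\QT(A)$.
\end{df}

Since $d(a)\le1$ on $\QT(A)$ for $a\in A_+$, each of (1), (3) and (4) implies
(2). From \cite{Fu26} we use the part of the main theorem that does not need
exactness.

\begin{thm}[{\cite[Theorem 1.1]{Fu26}}]\label{Fu}
Under the hypotheses of Theorem \ref{main},
\[
(1)\Rightarrow(2)\Leftrightarrow(3)\Rightarrow(4)\Rightarrow(5)\Rightarrow(6)
\Rightarrow(7).
\]
\end{thm}

\section{Tracial non-degeneracy}

All the weak hypotheses of the main theorems will enter through one condition. It
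says that tuples of a fixed length can be perturbed so as not to vanish.

\begin{df}
Let $k\in\N$ and $e\in A_+^1$. We say that $({\rm N}_k)$ \emph{holds at $e$} if,
for every $\ep>0$, the tuples $(z_1,\dots,z_k)\in(\ol{Ae})^k$ with
\begin{equation}\label{N}
k\sum_{j=1}^k\rk_\tau(z_j)\ge2\tau(e)-d_\tau(e)-\ep
\quad\text{for all }\tau\in\QT(\tA)
\end{equation}
are norm dense in $(\ol{Ae})^k$. We call $A$ \emph{tracially non-degenerate} if
there is $k$ such that $({\rm N}_k)$ holds at every $e\in A_+^1$.
\end{df}

Note that $2\tau(e)-d_\tau(e)\le\tau(e)$. The two sides are close when $e$ is
close in rank to a projection, and this is the case we shall use.

\begin{prop}\label{halfN}
If $A$ has uniform tracial halving, then $A$ is tracially non-degenerate.
\end{prop}

\begin{proof}
Let $c\le1$ be as in Definition \ref{Dhalf}, and let $k\ge4/c$. It is enough to
perturb one coordinate. Let $e\in A_+^1$, $z\in\ol{Ae}$, $\ep>0$ and
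$0<\eta<\ep/25$. Put $g=f_\eta(|z|)$ and $p=(1-g)e^2(1-g)\in\Her(e)$. Then
$\|zh\|\le4\eta$ for every contraction $h\in\Her(p)$, and $d(p)+\rk z\ge d(e)$
by Lemma \ref{rank}(3). By Dini's theorem there is $s>0$ with
$\tau(f_s(p))+\rk_\tau(z)>\tau(e)-\ep$ on $\QT(\tA)$. Halving $f_s(p)$, we obtain
a contraction $x\in\Her(p)$ with
\[
x^2=0,\qquad\tau(x^*x)\ge c(\tau(e)-\rk_\tau(z))-2\ep .
\]
Put $z'=z+\eta^{1/2}x\in\ol{Ae}$.

The elements $x^*x$ and $xx^*$ of $\Her(e)$ are orthogonal, so $2\rk x\le d(e)$.
Hence
\begin{equation}\label{h1}
\rk z\le\rk z'+d(e)/2 .
\end{equation}
Next let $h=f_{\ep/2}(x^*x)$. Since $\|z'h-\eta^{1/2}xh\|<5\eta$, Lemma
\ref{rank}(1) gives
\[
\rk_\tau(z')\ge d_\tau\big((|xh|-5\eta^{1/2})_+\big)
\ge d_\tau((x^*x-\ep)_+)\ge\tau(x^*x)-\ep
\ge c(\tau(e)-\rk_\tau(z))-3\ep .
\]
Together with \eqref{h1}, this yields
\[
2\rk_\tau(z')\ge(1+c)\rk_\tau(z')\ge\tfrac c2(2\tau(e)-d_\tau(e))-3\ep .
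\]
So $k\rk_\tau(z')\ge2\tau(e)-d_\tau(e)-6\ep/c$. Both $\ep$ and $\eta$ can be taken
arbitrarily small.
\end{proof}

\begin{prop}\label{rrN}
If $A$ or $Q_A$ has finite real rank, then $A$ is tracially non-degenerate.
\end{prop}

\begin{proof}
Let $k\ge2$ exceed the real rank in question. Let $e\in A_+^1$,
$z_1,\dots,z_k\in\ol{Ae}$ and $\ep,\eta>0$. Put $h_j=z_j+z_j^*$. We claim that
there are $c_j\in\tA_{sa}$ with $\|c_j\|<\eta$ such that the column
$H=(h_j+c_j)_{j\le k}$ satisfies $\rk_\tau(H)\ge1-\ep$ on $\QT(\tA)$.

This is immediate if $A$ has real rank less than $k$. Otherwise we work in
$\widetilde{Q_A}=(l^\infty(A)+\C1)/J_A$. Choose self-adjoint perturbations of
norm less than $\eta$ there, so that the sum of the squares is at least some
$\lambda>0$. Lift them to self-adjoint sequences $\{c_{j,i}\}_i$ of norm less
than $\eta$, and put $H_i=(h_j+c_{j,i})_{j\le k}$. The elements
$u_i=(\lambda-H_i^*H_i)_+$ form a sequence in $J_A$, and
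$1-\rk_\tau(H_i)\le\|u_i\|_2^2/\lambda^2$. A large $i$ proves the claim.

Put $e_1=f_\ep(e)$, $e_2=f_{\ep/2}(e)$ and
\[
z_j'=z_j+c_je_2-\tfrac12e_2c_je_2\in\ol{Ae}.
\]
Then $\|z_j'-z_j\|<2\eta$ and $(z_j'+z_j'^*)e_1=(h_j+c_j)e_1$. By Lemma
\ref{rank}(4) with $b=1$,
\[
2\sum_j\rk_\tau(z_j')\ge\rk_\tau(He_1)\ge d_\tau(e_1)-\ep\ge\tau(e)-2\ep .
\qedhere
\]
\end{proof}

\begin{prop}\label{compN}
Suppose that $A$ is unital, or separable and algebraically simple, with
$\QT(A)\ne\emptyset$. If $A$ has tracially bounded comparison, then $A$ is
tracially non-degenerate.
\end{prop}

\begin{proof}
Let $m,R$ be as in Definition \ref{Dcomp}(2). Choose a strictly positive
$u\in A_+^1$, with $u=1_A$ in the unital case, and $s_0>0$ with
$\beta=\inf_{\tau\in\QT(A)}\tau(f_{s_0}(u))>0$. Choose $n$ with $n\beta-1\ge R$,
and put $k=(m+1)n$.

Let $e\in A_+^1$. View a $k$-tuple in $\ol{Ae}$ as $m+1$ columns
$Z_0,\dots,Z_m$ of length $n$. Multiplying on the left by $f_s(u)$ for a small
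$s\le s_0$, we may assume that $v=f_{s/2}(u)$ is a left unit for all their
entries. For $\eta>0$ put
\[
b_i=v\otimes1_n-f_\eta(|Z_i^*|)\in M_n(A)_+,\qquad Z_i'=f_{2\eta}(|Z_i^*|)Z_i .
\]
Then $\|Z_i-Z_i'\|\le4\eta$ and $b_iZ_i'=0$. Since $\rk Z_i\le1$, we also have
$d(b_i)\ge n\beta-1\ge R$ on $\QT(A)$. Let $b=\bigoplus_ib_i$, and let $Z'$ be
the column of length $k$ formed from the $Z_i'$.

Given $\dt>0$, choose a column $r$ with $\|e-r^*br\|_2<\dt$. The column
$W=b^{1/2}re$ has entries in $\ol{Ae}$, and $W^*Z'=0$. For $\lambda>0$, the column
$Z''=Z'+\lambda W$ therefore satisfies $Z''^*Z''\ge\lambda^2W^*W$. So the ranks of
its entries add up to at least $\rk W=\rk(er^*bre)$.

Fix $t>0$. By Lemma \ref{rank}(2), $e-r^*br=y+w$ with $\|y\|\le2t$ and
$\rk w\le\dt^2/t^2$. Lemma \ref{rank}(1) now gives
\[
\rk_\tau(W)\ge d_\tau((e^3-3t)_+)-\dt^2/t^2\ge\tau(e)-(3t)^{1/3}-\dt^2/t^2 .
\]
Take $\eta$ and $t$ small, then $\dt$ small, and finally $\lambda$ small.
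\end{proof}

\section{Generic elements have maximal rank}

Until the end of the proof of Theorem \ref{generic}, we assume that $A$ has no
nonzero finite-dimensional representations, and we fix $k$ such that
\begin{equation}\label{standing}
({\rm N}_k)\text{ holds at }f_{1/4}(c)\text{ for all $c$ in a dense subset of }A_+^1.
\end{equation}
Let $\partial$ be the set of extreme points of $\QT(\tA)$ other than $\chi$.

Let $\tau_0\in\partial$. We need the following facts from
\cite[Sections 3 and 4]{Haa}. There are a finite $AW^*$-factor $M$ and a unital
$*$-homomorphism $\pi:\tA\to M$ such that $\tau_0$ is the composition of $\pi$
with the faithful normal quasitrace of $M$. The unit ball of $\pi(\tA)$ is dense
in that of $M$ for the 2-norm. On bounded sets, the algebraic operations, the
continuous functional calculus and the quasitrace are continuous for the 2-norm.

Since $\tau_0$ is extreme and differs from $\chi$, it has norm one on $A$. Hence
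the unit ball of $\pi(A)$ is dense as well. As $A$ has no finite-dimensional
representations, $M$ is of type ${\rm II}_1$. So projections in matrices over $M$
are compared by the quasitrace, and a projection has subprojections of every
smaller dimension.

Write $x\equiv_\theta y$ if $\rk_\sigma(x-y)<\theta$ for all $\sigma$ in some
neighbourhood of $\tau_0$ in $\QT(\tA)$.

\begin{lem}\label{local}
Let $\tau_0\in\partial$ and $\theta>0$.

{\rm(1)} Let $g'\lhd g$ in $M_n(\tA)_+^1$ and $h\in M_l(\tA)_+$, and suppose that
$d_{\tau_0}(g)\le d_{\tau_0}(h)$. Then $g'\equiv_\theta\beta h\alpha$ for some
$\beta\in M_{n,l}(\tA)$ and $\alpha\in M_{l,n}(\tA)$.

{\rm(2)} For $t\in(0,1)$ there is $c\in A_+^1$ such that
$|\tau_0(f_{2^{-i}}(c))-t|<\theta$ for $i=1,\dots,5$.

{\rm(3)} If $h\in\tA_+$ and $d_{\tau_0}(h)>2\gamma$, then there are orthogonal
$p,q\in\Her(h)_+$ with $d_{\tau_0}(p),d_{\tau_0}(q)>\gamma$.
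\end{lem}

\begin{proof}
(1) Let $v$ be a partial isometry over $M$ from the support of $\pi(g)$ into the
support of $\pi(h)$. Then $\pi(g)v^*f_s(\pi(h))v\to\pi(g)$ in 2-norm as $s\to0$.
Fix a small $s$ and approximate $v$ by matrices over $\pi(\tA)$. Since $f_s(h)$ is
a multiple of $h$, we obtain $\beta_0,\alpha_0$ with
$\|g-\beta_0h\alpha_0\|_{2,\tau_0}^2<\theta/16$. This inequality persists on a
neighbourhood of $\tau_0$. By Lemma \ref{rank}(2) with $s=1/4$, we can write
$g=\beta_0h\alpha_0+y+w$ with $\|y\|\le1/2$ and $w\equiv_\theta0$. Multiplying by
$g'$ on the right gives
\[
g'=(1-y)^{-1}\beta_0\,h\,\alpha_0g'+(1-y)^{-1}wg'.
\]

(2) Approximate a projection of dimension $t$ in $M$ by positive contractions of
$\pi(A)$.

(3) Split the support of $\pi(h)$ into projections $P_1,P_2$ of equal dimension.
Choose self-adjoint contractions $c_i\in\tA$ with $\pi(c_i)\to P_1-P_2$. The
elements $c_i'=f_{1/i}(h)c_if_{1/i}(h)$ lie in $\Her(h)$ and have the same limit.
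For large $i$, take the positive and negative parts of $c_i'$.
\end{proof}

The next lemma contains the dimension count. It is essential that $\dt$ depends
only on $\gamma$ and $k$, and that $U$ does not depend on $S$.

\begin{lem}\label{count}
For every $\gamma>0$ there is $\dt=\dt(\gamma,k)>0$ with the following property.
Let $\tau_0\in\partial$ and $p,q\in\tA_+$ with
$d_{\tau_0}(p),d_{\tau_0}(q)>\gamma$. Then $\tau_0$ has a neighbourhood $U$ in
$\QT(\tA)$ such that, for every $S\in\tA$, there are elements $y\in q\tA p$ of
arbitrarily small norm with
\[
\rk_\sigma(q(S+y)p)\ge\dt\quad\text{for all }\sigma\in U .
\]
\end{lem}

\begin{proof}
Choose $n$ so large that $m=\lceil2n/\gamma\rceil$ satisfies $m\ge2$ and
$km\le n^2$. Put $\dt=(km)^{-2}$, and choose $\theta>0$ with
\begin{equation}\label{theta}
\big(4+k^2(2m+3)\big)\theta\le\frac1{2m}.
\end{equation}
By Lemma \ref{local}(2) there is $c\in A_+^1$ such that the elements
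$e_i=f_{2^{-i-1}}(c)$ satisfy
\begin{equation}\label{ei}
\Big|\sigma(e_i)-\frac3{2m}\Big|<\theta\qquad(i=0,\dots,4)
\end{equation}
at $\sigma=\tau_0$. These conditions on $c$ are open. By \eqref{standing} we may
therefore assume that $({\rm N}_k)$ holds at $e_1$. We have $e_i\lhd e_{i+1}$, and
\[
m\,d_{\tau_0}(e_2)\ge1,\qquad n\,d_{\tau_0}(e_3)\le n\tau_0(e_4)\le2n/m\le\gamma .
\]
Put $F=e_2\otimes1_n$. Three applications of Lemma \ref{local}(1) give
$w_l,v_l\in\tA$, columns $\beta,\beta'\in M_{n,1}(\tA)$ and rows
$\alpha,\alpha'\in M_{1,n}(\tA)$ such that
\begin{equation}\label{fact}
1\equiv_\theta\sum_{l=1}^mw_le_2v_l,\qquad
F\equiv_\theta\beta q^2\alpha,\qquad F\equiv_\theta\beta'p^2\alpha'.
\end{equation}
Let $U$ be a neighbourhood of $\tau_0$ on which \eqref{ei} and the three rank
estimates in \eqref{fact} hold. From now on all ranks are taken at an arbitrary
$\sigma\in U$. By \eqref{ei},
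\begin{gather}
2\sigma(e_1)-d_\sigma(e_1)\ge2\sigma(e_1)-\sigma(e_2)\ge\frac3{2m}-3\theta,
\label{big}\\
\rk(e_1-e_1^2)\le\sigma(e_2)-\sigma(e_0)\le2\theta.\label{proj}
\end{gather}

Since $km\le n^2$, we can assign distinct positions $[j,l]$ of an $n\times n$
matrix to the pairs $(j,l)$ with $j\le k$ and $l\le m$. Define linear maps
$\Phi_1,\dots,\Phi_k:\tA\to\tA$ by
\[
\Phi_j(X)=\sum_{l=1}^mw_l\,(\beta qXp\alpha')_{[j,l]} .
\]
Then
\begin{equation}\label{Phi}
\rk\Phi_j(X)\le m\rk(qXp).
\end{equation}

Let $S\in\tA$, and put $z_j=\Phi_j(S)e_1\in\ol{Ae_1}$. By $({\rm N}_k)$ and
\eqref{big}, there are arbitrarily small $c_1,\dots,c_k\in\ol{Ae_1}$ with
\begin{equation}\label{use}
k\sum_{j=1}^k\rk(z_j+c_j)\ge\frac3{2m}-4\theta .
\end{equation}
Let $Y\in M_n(\tA)$ have the entry $v_lc_j$ in position $[j,l]$ and zeros
elsewhere. Put $y=q\alpha Y\beta'p$. Its norm is at most a fixed multiple of
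$\max_j\|c_j\|$.

By \eqref{fact}, the matrix
$\beta qyp\alpha'=(\beta q^2\alpha)Y(\beta'p^2\alpha')$ differs from $FYF$ by a
matrix of rank less than $2\theta$. The $[j,l]$ entry of $FYF$ is $e_2v_lc_j$,
because $c_je_2=c_j$. The first relation in \eqref{fact} then gives
$\rk(\Phi_j(y)-c_j)\le(2m+1)\theta$. Also
$\rk(c_j-c_je_1)\le\rk(e_1-e_1^2)\le2\theta$ by \eqref{proj}. So
$\Phi_j(S+y)e_1$ and $z_j+c_j$ differ by an element of rank at most
$(2m+3)\theta$. Now \eqref{Phi}, \eqref{use} and \eqref{theta} yield
\[
k^2m\rk(q(S+y)p)\ge\frac3{2m}-4\theta-k^2(2m+3)\theta\ge\frac1m .\qedhere
\]
\end{proof}

We treat two cases together. Either $a,b\in\tA_+$ are arbitrary and
$E=\ol{b\tA a}$, or $a=b=1$ and $E=\tA_{sa}$. In both cases $E$ is a real Banach
space. Put
\[
\mu(\tau)=\min\{d_\tau(a),d_\tau(b)\},
\]
so that $\rk_\tau(x)\le\mu(\tau)$ for all $x\in E$.

\begin{lem}\label{raise}
Let $\gamma>0$, and let $\dt=\dt(\gamma,k)$. Suppose that $x_0\in E$ and
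$\tau_0\in\partial$ satisfy $\mu(\tau_0)-\rk_{\tau_0}(x_0)>2\gamma$. Then there
are an open neighbourhood $V\subset E$ of $x_0$ and a closed neighbourhood
$U\subset\QT(\tA)$ of $\tau_0$ such that
\[
W=\{x\in V:\rk_\sigma(x)>\rk_{\tau_0}(x_0)+\dt/2\text{ for all }\sigma\in U\}
\]
is open and dense in $V$.
\end{lem}

\begin{proof}
For any choice of $V$ and $U$, the set $W$ is open by Lemma \ref{rank}(1) and
compactness of $U$.

Choose $s>0$ such that
\begin{equation}\label{cut}
\sigma(f_{2s}(|x_0|))>\rk_{\tau_0}(x_0)-\dt/2
\end{equation}
at $\sigma=\tau_0$. Put $g=f_s(|x_0|)$ and $t=g|x_0|^{-2}x_0^*\in\tA$, so that
$tx_0=g$. Let $g_1=f_{s/2}(|x_0|)$, $g_2=f_{s/2}(|x_0^*|)$ and
\[
p=(1-g_1)a^2(1-g_1)\in\Her(a),\qquad q=(1-g_2)b^2(1-g_2)\in\Her(b).
\]
Since $g_1t=t=tg_2$, we have $pt=0=tq$. By Lemma \ref{rank}(3), both $p$ and $q$
have rank greater than $2\gamma$ at $\tau_0$. In the self-adjoint case $p=q$. We
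then use Lemma \ref{local}(3) to replace $p,q$ by two orthogonal elements of
$\Her(p)_+$ of rank greater than $\gamma$. The relations $pt=tp=qt=tq=0$ hold for
these new elements.

Let $U$ be a closed neighbourhood of $\tau_0$ on which \eqref{cut} and the
conclusion of Lemma \ref{count} hold. Let
$V=\{x\in E:\|t\|\,\|x-x_0\|<1\}$. For $x\in V$ define
\[
t_x=(1+t(x-x_0))^{-1}t=t(1+(x-x_0)t)^{-1},\qquad S(x)=x-xt_xx .
\]
Elementary row and column operations transform
\[
\begin{pmatrix}x&0\\0&1-t_xx\end{pmatrix}\quad\text{into}\quad
\begin{pmatrix}x&x\\t_xx&1\end{pmatrix}\quad\text{and then into}\quad
\begin{pmatrix}S(x)&0\\0&1\end{pmatrix}.
\]
Moreover $1-t_xx=(1+t(x-x_0))^{-1}(1-g)$. Hence
\begin{equation}\label{schur}
\rk_\sigma(x)=1-\rk_\sigma(1-g)+\rk_\sigma(S(x))
\ge\sigma(f_{2s}(|x_0|))+\rk_\sigma(S(x)).
\end{equation}

Fix $x\in V$, and choose a small $y\in q\tA p$ as in Lemma \ref{count} for
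$S=S(x)$. Put $y'=y$ in the first case and $y'=y+y^*$ in the self-adjoint case.
In both cases $y'\in E$, $qy'p=qyp$ and $ty'=y't=0$. We may assume that
$x+y'\in V$. Then $t_{x+y'}=t_x$ and $t_xy'=y't_x=0$, so
\[
S(x+y')=S(x)+y'.
\]
This element has rank at least $\dt$ on $U$. By \eqref{schur} and \eqref{cut},
$x+y'\in W$.
\end{proof}

\begin{thm}\label{generic}
Suppose in addition that $A$ is separable. Then the elements $x\in E$ with
\[
\rk_\tau(x)=\mu(\tau)\quad\text{for all }\tau\in\partial
\]
form a residual subset of $E$.
\end{thm}

\begin{proof}
For rational $\gamma>0$ and an integer $i\ge0$, put $\dt=\dt(\gamma,k)$ and
\[
B_{\gamma,i}=\{(x,\tau)\in E\times\partial:\ \mu(\tau)-\rk_\tau(x)>2\gamma,\ \
i\dt/2\le\rk_\tau(x)\le(i+1)\dt/2\}.
\]
It suffices to show that each of these countably many sets has a meagre
projection to $E$.

Let $(x_0,\tau_0)\in B_{\gamma,i}$, and take $V,U,W$ from Lemma \ref{raise}. If
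$x\in W$ and $\tau\in U$, then $\rk_\tau(x)>(i+1)\dt/2$. So
$B_{\gamma,i}\cap(V\times U)$ projects into $V\setminus W$, which is nowhere
dense. As $B_{\gamma,i}$ is a subspace of a separable metrizable space, countably
many of the neighbourhoods $V\times U$ cover it.
\end{proof}

\begin{rem}\label{choquet}
Let $A$ be separable. Each function $\tau\mapsto\rk_\tau(x)$ is an increasing
limit of continuous affine functions on the metrizable compact convex set
$\QT(\tA)$. By Choquet's theorem and monotone convergence, two such functions
which agree on $\partial\cup\{\chi\}$ agree everywhere.
\end{rem}

We say that $x\in\tA$ has \emph{full rank} if $\rk_\tau(x)=1$ for all
$\tau\in\QT(\tA)$.

\begin{cor}\label{full}
Let $A$ be a tracially non-degenerate \CA\ without nonzero finite-dimensional
representations. Then the elements of full rank are dense in $\tA$, and the
self-adjoint elements of full rank are dense in $\tA_{sa}$.
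\end{cor}

\begin{proof}
If $A$ is separable, apply Theorem \ref{generic} with $a=b=1$. Add the open dense
condition $\chi(x)\ne0$, and use Remark \ref{choquet}.

In general, it is enough to place any given element of $A$ in a separable
subalgebra which satisfies \eqref{standing} and has no finite-dimensional
representations. We make two observations.

First, suppose that $e,z_1,\dots,z_k$ satisfy \eqref{N}. Then there is a separable
subalgebra containing them, all of whose quasitraces of norm at most one satisfy
\eqref{N} with $2\ep$ in place of $\ep$. If not, choose a violating quasitrace on
each such subalgebra, and take the limit along an ultrafilter refining the order
filter of these subalgebras. This is a quasitrace on $A$. By lower semicontinuity
of ranks, it violates \eqref{N}.

Second, let $I_n(B)$ be the closed ideal of a \CA\ $B$ generated by the values of
the standard polynomial of degree $2n$. By the Amitsur--Levitzki theorem, $B$ has
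no nonzero finite-dimensional representations if and only if $I_n(B)=B$ for all
$n$.

Now construct separable subalgebras $A_1\subset A_2\subset\cdots$, with the given
element in $A_1$, and increasing countable sets $D_i\subset A_i$ which are dense
in $A_i$ and meet $(A_i)_+^1$ densely. We require $A_i\subset I_n(A_{i+1})$ for
all $n$. For every $e=f_{1/4}(c)$ with $c\in D_i\cap A_+^1$, every tuple in
$(D_ie)^k$ and every rational $\ep>0$, we also require that $A_{i+1}$ contain a
tuple in $(\ol{Ae})^k$, within $\ep$ of the given one, which satisfies \eqref{N}
for all quasitraces of norm at most one on $A_{i+1}$. The first observation makes
this possible. Since $A_{i+1}\cap\ol{Ae}=\ol{A_{i+1}e}$, the closure of
$\bigcup_iA_i$ has the required properties.
\end{proof}

\section{Real rank zero, stable rank one and divisibility}

\begin{prop}\label{rr0}
If the self-adjoint elements of full rank are dense in $\tA_{sa}$, then $Q_A$ has
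real rank zero. If the elements of full rank are dense in $\tA$, then $Q_A$ has
stable rank one.
\end{prop}

\begin{proof}
The algebra $Q_A$ is an ideal of $Q_{\tA}$, and both properties pass to ideals. So
we work in $Q_{\tA}$. By density, it is enough to approximate an element $x$
represented by a bounded sequence of full rank elements $x_i$. By Dini's theorem
there are $s_i\to0$ with $1-\tau(f_{s_i}(|x_i|))<1/i$ on $\QT(\tA)$. Put
\[
u_i=x_i|x_i|^{-1}f_{s_i}(|x_i|).
\]
Then $u_i^*u_i=f_{s_i}(|x_i|)^2$ and $u_iu_i^*=f_{s_i}(|x_i^*|)^2$ tend to $1$ in
$\|\cdot\|_2$, and $\|x_i-u_i|x_i|\|\le2s_i$. So $x=u|x|$ for a unitary
$u\in Q_{\tA}$, and $x$ is the limit of the invertible elements $u(|x|+\ep)$.
These are self-adjoint when the $x_i$ are.
\end{proof}

The next argument goes back to Zhang \cite{Z91}. Tracial versions appear in
\cite{FL,Vac,Fu26,KT}, and the monoid computation is that of
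\cite[Lemma 1.9]{Weh}. We include a proof because we assume neither simplicity nor
a unit.

\begin{lem}\label{zhang}
Let $I$ be a \CA\ of real rank zero without nonzero finite-dimensional
representations. Let $p\in I$ be a projection, $n\in\N$ and $\ep>0$. Then there is
a $*$-homomorphism $h:M_n\to pIp$ with $\tau(p-h(1_n))\le\ep$ for every quasitrace
$\tau$ of norm at most one on $I$.
\end{lem}

\begin{proof}
The Murray--von Neumann monoid $V(I)$ has the refinement property
\cite[Lemma 2.3]{AP}. By induction, finitely many decompositions $s=s_i'+s_i''$,
$i=1,\dots,l$, have a common refinement
\begin{equation}\label{ref}
s=\sum_{F\subset\{1,\dots,l\}}s_F,\qquad s_i'=\sum_{F\ni i}s_F,\qquad
s_i''=\sum_{F\not\ni i}s_F .
\end{equation}

Fix an integer $L\ge n/\ep$. By Glimm's lemma \cite[Proposition 3.10]{RR} and real
rank zero, every irreducible representation of $I$ is nonzero on some projection
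$r$ such that $L[r]$ is represented by a projection in $I$. Such projections
therefore generate $I$ as an ideal. Since $I$ has an approximate unit of
projections, there are $r_1,\dots,r_\nu\in V(I)$ and the class $u$ of a projection
in $I$ such that $Lr_i\le u$ for all $i$, and $[p]$ is dominated by a multiple of
$\sum_ir_i$.

We can merge any two of the $r_i$. Suppose that $u=Lr+v$ and $Ls\le u$. Refinement
gives $s=s_i'+s_i''$ for $i=1,\dots,L$, with $s_i'\le Lr$ and $\sum_is_i''\le v$.
With the notation of \eqref{ref}, we have $L(r+s_\emptyset)\le u$ and
$s\le s_\emptyset+L^2r$. So both $r$ and $s$ are dominated by multiples of
$r+s_\emptyset$. After finitely many steps we obtain one $r$ with $Lr\le u$ and
$[p]\le lr$ for some $l$.

Write $[p]=\sum_{i=1}^lp_i$ with $r=p_i+p_i'$. By \eqref{ref}, $r=\sum_Fr_F$ and
$[p]=\sum_F|F|\,r_F$. Dividing each $|F|$ by $n$ with remainder, we get
$[p]=ny+w$ with $w\le nr$. This decomposition defines $h$, and
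$\tau(p-h(1_n))\le n/L\le\ep$.
\end{proof}

\begin{thm}\label{div}
Let $A$ have no nonzero finite-dimensional representations, and suppose that $Q_A$
has real rank zero. Then every positive contraction in a matrix algebra over $A$
is tracially diagonally divisible.
\end{thm}

\begin{proof}
We have $Q_{M_l(A)}=M_l(Q_A)$, which has real rank zero. So we may assume that
the given element $a$ lies in $A_+^1$. Let $\iota:A\to Q_A$ be the diagonal map,
and let $I$ be the closed ideal generated by $\iota(A)$. Then $I$ has real rank
zero. A finite-dimensional representation of $I$ vanishes on $\iota(A)$, hence is
zero.

Let $n\in\N$ and $\ep>0$. Choose orthogonal projections
$p_1,\dots,p_\nu\in\Her(\iota(a))$ and $\lambda_i\in[0,1]$ with
$\|\iota(a)-\sum_i\lambda_ip_i\|<\ep$. Apply Lemma \ref{zhang} to each $p_i$, with
tolerance $\ep^2/\nu$, to obtain maps $h_i$. Then
$\Phi=\sum_i\lambda_ih_i:M_n\to\Her(\iota(a))$ is c.p.c.\ order zero. By
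\eqref{tri}, $\|\iota(a)-\Phi(1_n)\|_{2,\tau}\le3\ep$ for every quasitrace $\tau$
of norm at most one on $Q_A$.

The algebra $\Her(\iota(a))$ is a quotient of
$\ol{a\,l^\infty(A)\,a}\subset l^\infty(\Her(a))$. By projectivity of the cone over
$M_n$ \cite[Theorem 10.2.1]{Lor}, $\Phi$ lifts to a sequence of c.p.c.\ order zero
maps $\phi_j:M_n\to\Her(a)$. Ultralimits of sequences in $\QT(\tA)$ define
quasitraces of norm at most one on $Q_A$. Hence
$\limsup_j\|a-\phi_j(1_n)\|_2\le3\ep$.
\end{proof}

\section{Tracial strict comparison and hereditary surjectivity}

Throughout this section, $A$ is as in Theorem \ref{main} and is weakly tracially
diagonally divisible. We use Notation \ref{Nsimple}. Inequalities between ranks
are understood to hold at every point of $T$.

The next proposition takes over the role that infima in the Cuntz semigroup play
in the stable rank one theory of \cite{T20,APRT}.

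\begin{prop}\label{min}
Let $a,b\in P_+$ with $d(a)\le d(b)$. Then the elements $v$ with $\rk v=d(a)$ are
dense in $\ol{b(A\otimes\K)a}$, and also in $\ol{a(A\otimes\K)b}$.
\end{prop}

\begin{proof}
We may assume that $C=\Her(a+b)\subset P$ is nonzero. It is separable, simple and
non-elementary, so it has no finite-dimensional representations. The inclusion of
$C$ in $A\otimes\K$ induces an isomorphism of Cuntz semigroups. So every
$\tau\in\QT(C)$ is the restriction of $\lambda\tau'$ for some $\tau'\in T$ and
$\lambda>0$; cf.\ \cite[Lemma 7.9]{Fu26}. For a fixed nonzero $c\in C_+^1$ we have
$\lambda\le1/\min_{\sigma\in T}\sigma(c)$. Thus weak tracial diagonal divisibility
with $n=2$ gives uniform tracial halving for $C$.

By Proposition \ref{halfN}, Theorem \ref{generic} applies to $C$ and to
$E=\ol{b\widetilde Ca}=\ol{b(A\otimes\K)a}$. Here $\mu=d(a)$, and all ranks of
elements of $C$ vanish at $\chi$. By Remark \ref{choquet}, a generic $v\in E$
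satisfies $\rk v=d(a)$ for all bounded quasitraces on $C$, and hence on $T$. The
second assertion follows by taking adjoints.
\end{proof}

\begin{lem}\label{unit}
Let $a\in P_+$ and $c\in\Her(a)_+$ with $d(c)=d(a)$. If $x\in P$ and
$x^*x\in\Her(a)$, then $\|x(1-f_s(c))\|_2\to0$ as $s\to0$.
\end{lem}

\begin{proof}
The continuous functions $\tau\mapsto\tau(x(1-f_s(c))^2x^*)$ on $T$ decrease as
$s$ decreases. By Lemma \ref{rank}(3), they are bounded by
$\|x\|^2(d_\tau(a)-d_\tau(f_{2s}(c)))$, which tends to $0$ pointwise. Apply Dini's
theorem.
\end{proof}

\begin{thm}\label{tsc}
If $a,b\in P_+$ and $d(a)\le d(b)$, then $a\lesssim_2b$. In particular, $A$ has
tracial strict comparison.
\end{thm}

\begin{proof}
Take $v\in\ol{b(A\otimes\K)a}$ with $\rk v=d(a)$. By Lemma \ref{unit}, the elements
$a^{1/2}f_s(v^*v)a^{1/2}$ converge to $a$ in $\|\cdot\|_2$. Each of them is Cuntz
subequivalent to $vv^*$, and hence to $b$.
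\end{proof}

\begin{lem}\label{dense}
For $h\in\Aff_+(\TQT(A))$ and $\ep>0$ there is $b\in P_+$ with $|d(b)-h|<5\ep$ on
$T$.
\end{lem}

\begin{proof}
We may assume that $h\ne0$ and $h>5\ep$ on $T$. For $a\in P_+$ put
$\hat a(\tau)=\tau(a)$. These functions separate the points of the compact convex
set $[0,1]\cdot T$. Together with the constants, they therefore span a dense
subspace of its continuous affine functions. Since $h(0)=0$, the constants are not
needed to approximate $h$. Taking direct sums, we find $a_1,a_2\in P_+^1$ with
$|h-(\hat a_1-\hat a_2)|<\ep$ on $T$.

We convert $\hat a_i$ into a rank by the rounding used in
\cite[Proposition 5.4]{Fu26} and \cite{T26}. Choose $n$ with $d(a_i)/n<\ep$, and a
c.p.c.\ order zero map $\phi:M_n\to\Her(a_i)$ with
$|\tau(\phi(1_n))-\tau(a_i)|<\ep$ on $T$. Put $g=\phi(e_{1,1})$ and
$p_i=\bigoplus_{j=1}^n(g-j/n)_+$. Then
\[
d_\tau(p_i)\le n\tau(g)\le d_\tau(p_i)+d_\tau(g),\qquad
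n\tau(g)=\tau(\phi(1_n)),\qquad d_\tau(g)\le d_\tau(a_i)/n .
\]
So $|d(p_i)-\hat a_i|<2\ep$. In particular, $d(p_2)\le d(p_1)$.

By Proposition \ref{min} there is $c\in\Her(p_1)_+$ with $d(c)=d(p_2)$. By Dini's
theorem, $d(f_{2s}(c))>\hat a_2-2\ep$ for some $s>0$. Put
$b=(1-f_s(c))p_1^2(1-f_s(c))$. Lemma \ref{rank}(3) gives
\[
h-5\ep<d(p_1)-d(p_2)\le d(b)\le d(p_1)-\hat a_2+2\ep<h+5\ep .\qedhere
\]
\end{proof}

\begin{thm}\label{surj}
Let $a\in(A\otimes\K)_+$ and $h\in\LAff_+(\TQT(A))$ with $h\le d(a)$. Then
$h=d(b)$ for some $b\in\Her(a)_+$. In particular, $\Gamma$ is hereditary
surjective.
\end{thm}

\begin{proof}
We may assume that $h\neq0$. Write $h=\sup_nh_n$ with $h_n\in\Aff_+(\TQT(A))$.
After discarding zero terms and rescaling, we have $0<h_1<h_2<\cdots$ on $T$. Let
\[
X_0=\{x\in\Her(a)\cap P:\rk x<h_m\text{ for some }m\},
\]
and let $X$ be its norm closure. By Lemma \ref{rank}(1), $\rk x\le h$ for all
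$x\in X$, and the sets $G_n=\{x\in X:\rk x>h_n\}$ are open in $X$. We show that
each $G_n$ is dense. Baire's theorem then gives $x\in\bigcap_nG_n$, and $b=x^*x$
has rank $h$.

Let $x\in X_0$ and $\ep>0$. Choose $m\ge n$ with $\rk x<h_m$. By Lemma \ref{dense}
there is $c\in P_+$ with $h_{m+1}<d(c)<h_{m+2}$. Choose $\theta>0$ smaller than
$h_{m+1}-h_m$ and $h_{m+3}-h_{m+2}$ on $T$. By Dini's theorem,
$d(f_s(a))>h_{m+2}$ for some $s>0$. Put $a'=f_s(a)+x^*x+xx^*$. Then
$x\in\Her(a')\subset\Her(a)\cap P$ and $d(c)<d(a')$.

By Proposition \ref{min}, there is $v\in\ol{c(A\otimes\K)|x|}$ with
$\rk v=\rk x$. By Lemma \ref{unit} and Lemma \ref{rank}(2), for small $t>0$ we can
write
\[
x=xf_t(v^*v)+y+w,\qquad\|y\|<\ep,\quad w\in\Her(a'),\quad\rk w<\theta .
\]
Put $\psi(\lambda)=f_t(\lambda)/\lambda$ and $u=x\psi(v^*v)v^*$. Then
$xf_t(v^*v)=uv$, with $u\in\ol{a'(A\otimes\K)c}$ and $v\in\ol{c(A\otimes\K)a'}$.

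Apply Proposition \ref{min} to $c$ and $a'$. We obtain $u',v'$ in these two spaces
with $\rk u'=\rk v'=d(c)$ and $\|u'v'-uv\|<\ep$. By Lemma \ref{rank}(4),
$\rk(u'v')=d(c)$. Hence $x'=u'v'+w\in\Her(a')$ satisfies
\[
\|x'-x\|<2\ep,\qquad h_m<\rk x'<h_{m+3}.
\]
So $x'\in X_0\cap G_n$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{general}}

\begin{proof}[Proof of Theorem \ref{general}]
Let (N) denote tracial non-degeneracy.

(a) $\Rightarrow$ (b) and (c) $\Rightarrow$ (d) are trivial, and
(d) $\Rightarrow$ (b) is \cite[Proposition 1.2]{BP}.

(a) $\Rightarrow$ (e) is Theorem \ref{div}.

(e) $\Rightarrow$ (f) holds because $|\tau(a)-\tau(b)|\le3\|a-b\|_{2,\tau}^{1/2}$
for positive contractions and quasitraces of norm at most one
\cite[Lemma 3.10]{Fu26}.

(f) $\Rightarrow$ (g) is trivial, and (g) $\Rightarrow$ (h) was noted after
Definition \ref{Dhalf}.

(h) $\Rightarrow$ (N) is Proposition \ref{halfN}, and (b) $\Rightarrow$ (N) is
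Proposition \ref{rrN}.

(N) $\Rightarrow$ (i) is Corollary \ref{full}, and (i) $\Rightarrow$ (a) is
Proposition \ref{rr0}.

(N) $\Rightarrow$ (c) follows from the same two results.

Finally, each of the sufficient conditions implies (N), by Proposition \ref{rrN}
or Proposition \ref{compN}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The algebra $A$ has no nonzero finite-dimensional representations. By Theorem
\ref{general}, the properties (3), (6), (7), (9), (10), (11) and (12) are
equivalent to one another and to tracial non-degeneracy. By Theorem \ref{Fu}, they
are also equivalent to (2), (4) and (5).

(4) $\Rightarrow$ (8) is \cite[Lemma 3.11]{Fu26}, which bounds differences of
quasitraces on $\Her(a)$ in terms of $\|\cdot\|_2$. The implication
(8) $\Rightarrow$ (6) is immediate.

(8) $\Rightarrow$ (13) is Theorem \ref{tsc}, and (13) $\Rightarrow$ (14) is
immediate. By Proposition \ref{compN}, (14) implies tracial non-degeneracy.

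(8) $\Rightarrow$ (15) is Theorem \ref{surj}, and (15) $\Rightarrow$ (1) is
immediate. The implication (1) $\Rightarrow$ (2) is part of Theorem \ref{Fu}.

The last assertion follows from Propositions \ref{rrN} and \ref{compN}.
\end{proof}

\section{Applications}

\subsection{Ranks of operators and pureness}

\begin{cor}\label{allranks}
Let $A$ be as in Theorem \ref{main}. If $A$ has finite real rank or finite stable
rank, or is unital with finite radius of comparison, then
$\Gamma:\Cu(A)\to\LAff_+(\TQT(A))$ is surjective.
\end{cor}

\begin{proof}
By Theorem \ref{main}, we may apply Theorem \ref{surj} to a strictly positive
element $a$ of $A\otimes\K$. This element has $d(a)=\infty$ on $T$.
\end{proof}

Recall that $A$ is \emph{pure} if $\Cu(A)$ is almost unperforated and almost
divisible \cite{W12}. The first condition says that $(n+1)x\le ny$ implies
$x\le y$. The second says that for $a\in(A\otimes\K)_+$, $\ep>0$ and $n\in\N$,
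there is $y\in\Cu(A)$ with $ny\le[a]$ and $[(a-\ep)_+]\le(n+1)y$.

\begin{cor}\label{pure}
Let $A$ be a simple separable non-elementary \CA\ with $\TQT(A)\ne\{0\}$. Suppose
that $A$ has $m$-comparison for some $m\ge0$. Then $A$ has strict comparison, is
pure and has stable rank one, and $\Gamma$ is surjective. If $A$ is nuclear, then
it is $\mathcal Z$-stable.
\end{cor}

\begin{proof}
All the properties involved are invariant under stable isomorphism. Replacing $A$
by $\Her(e)$ for a nonzero $e\in\Ped(A)_+$, we may assume that $A$ is
algebraically simple. Then all the properties of Theorem \ref{main} hold, and
$\Gamma$ is surjective by Theorem \ref{surj}.

For strict comparison, we use the familiar device of reserving a small piece of
the larger element to absorb a tracially small error. Let
$a,b\in(A\otimes\K)_+$ with $d(a)<d(b)$ on $T$. Let $\ep>0$ and $a'=(a-\ep)_+$.
Then $d_\tau(a')\le\tau(f_{\ep/2}(a))<d_\tau(b)$. By Dini's theorem we may replace
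$b$ by a cut-down, and assume that $b\in P_+$ and $d(a')+\dt<d(b)$ on $T$ for some
$\dt>0$.

Glimm's lemma gives $g\in\Her(b)_+$ with $\|g\|=1$ and $d(g)<\dt$ on $T$. It also
gives nonzero orthogonal positive elements $e_0,\dots,e_m\in\Her(f_{1/2}(g))$. The
element
\[
b'=(1-f_{1/4}(g))b^2(1-f_{1/4}(g))\in\Her(b)
\]
is orthogonal to all the $e_i$, and $d(a')<d(b')$. Choose $\theta>0$ with
$d(e_i)>\theta$ on $T$ for all $i$. By tracial strict comparison and Lemma
\ref{rank}(2), we can write $a'=r^*b'r+y+w$, where $y$ and $w$ are self-adjoint,
$\|y\|<\ep$ and $\rk w<\theta$ on $T$. Thus $a'\le r^*b'r+|w|+\|y\|$. Using
$m$-comparison for $|w|$, we get
\[
(a-2\ep)_+\lesssim b'\oplus|w|\lesssim b'\oplus e_0\oplus\dots\oplus e_m\lesssim b .
\]
Hence $a\lesssim b$.

Strict comparison, applied to cut-downs, gives almost unperforation. For almost
divisibility, let $a$, $\ep$ and $n$ be given, with $(a-\ep)_+\neq0$. Choose $b$
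with $d_\tau(b)=\tau(f_{\ep/2}(a))/(n+\frac12)$. Then $n\,d(b)<d(a)$ and
$d((a-\ep)_+)<(n+1)d(b)$ on $T$. So $y=[b]$ works, by strict comparison.

A simple separable \CA\ with a nonzero densely defined quasitrace, strict
comparison and tracial approximate oscillation zero has stable rank one
\cite[Theorem 1.1]{FL}; see also \cite{Lin}. Finally, simple separable nuclear pure
\CAs\ are $\mathcal Z$-stable \cite[Theorem B]{EHSSTW}.
\end{proof}

When $m=0$ and all quasitraces are traces, pureness in Corollary \ref{pure} is due
to Thiel \cite{T26}, and stable rank one then follows from \cite{Lin}.

\subsection{Uniform property \texorpdfstring{$\Gamma$}{Gamma}}

We refer to \cite[Section 10]{Fu26} for the definition of uniform property
$\Gamma$. Let $A$ be simple, separable, unital, non-elementary and nuclear, with a
tracial state. We use two known facts about such algebras. Real rank zero of the
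uniform tracial ultrapower implies uniform property $\Gamma$ \cite{OAI1}.
Conversely, uniform property $\Gamma$ implies properties (1)--(8) of Theorem
\ref{main} \cite[Theorem 10.6]{Fu26}.

\begin{cor}\label{gamma}
For such $A$, uniform property $\Gamma$ is equivalent to each property in Theorem
\ref{main}. In particular, $A$ has uniform property $\Gamma$ if its real rank, its
stable rank or its radius of comparison is finite.
\end{cor}

\begin{proof}
Quasitraces on $A$ are traces \cite{Haa}, so the uniform tracial ultrapower is a
quotient of $Q_A$. Combine Theorem \ref{main} with the two facts above.
\end{proof}

The case of stable rank one is contained in \cite{Fu26b}.

\begin{rem}\label{sharp}
(1) Let $A$ be Toms' simple nuclear algebra without uniform property $\Gamma$
\cite{Toms26}. By Corollary \ref{gamma}, both $A$ and $Q_A$ have infinite real rank
and infinite stable rank, and $A$ has infinite radius of comparison. So both
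alternatives in the dichotomy of Theorem \ref{general} occur.

(2) The algebra $A=C([0,1])$ has real rank one and stable rank one. Here
$\|\cdot\|_2$ is the supremum norm, and every projection of $Q_A$ is represented
by a sequence of scalars. So $Q_A$ does not have real rank zero. Thus the
hypothesis on finite-dimensional representations cannot be dropped.

(3) We do not decide whether $\Gamma$ is surjective for every simple separable
non-elementary \CA. By Corollary \ref{allranks}, a unital counterexample would have
infinite real rank, infinite stable rank and infinite radius of comparison.
\end{rem}

\begin{thebibliography}{99}

\bibitem{APRT} R.~Antoine, F.~Perera, L.~Robert and H.~Thiel,
{\itshape $C^*$-algebras of stable rank one and their Cuntz semigroups.}
Duke Math. J. {\bf 171} (2022), 33--99.

\bibitem{APRT2} R.~Antoine, F.~Perera, L.~Robert and H.~Thiel,
{\itshape Traces on ultrapowers of $C^*$-algebras.}
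J. Funct. Anal. {\bf 286} (2024), Article 110341.

\bibitem{AP} P.~Ara and E.~Pardo,
{\itshape Refinement monoids with weak comparability and applications to regular
rings and $C^*$-algebras.} Proc. Amer. Math. Soc. {\bf 124} (1996), 715--720.

\bibitem{BH} B.~Blackadar and D.~Handelman,
{\itshape Dimension functions and traces on $C^*$-algebras.}
J. Funct. Anal. {\bf 45} (1982), 297--340.

\bibitem{BP} L.~G.~Brown and G.~K.~Pedersen,
{\itshape $C^*$-algebras of real rank zero.}
J. Funct. Anal. {\bf 99} (1991), 131--149.

\bibitem{CP} J.~Cuntz and G.~K.~Pedersen,
{\itshape Equivalence and traces on $C^*$-algebras.}
J. Funct. Anal. {\bf 33} (1979), 135--164.

\bibitem{EHSSTW} S.~Evington, S.~Hua, C.~Schafhauser, A.~Seth, A.~Tikuisis and
S.~White, {\itshape Regular simple nuclear $C^*$-algebras.}
Preprint, arXiv:2610.09390.

\bibitem{Fu25} X.~Fu,
{\itshape From stable rank one to real rank zero: a note on tracial approximate
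oscillation zero.} Preprint, arXiv:2512.23911.

\bibitem{Fu26} X.~Fu, {\itshape Divisibility and real rank zero.}
Preprint, arXiv, May 2026.

\bibitem{Fu26b} X.~Fu,
{\itshape Stable rank one and Jiang--Su stability of tensor products.}
Preprint, arXiv:2612.35685.

\bibitem{FL} X.~Fu and H.~Lin,
{\itshape Tracial oscillation zero and stable rank one.}
Canad. J. Math. {\bf 77} (2025), 563--630.

\bibitem{Haa} U.~Haagerup,
{\itshape Quasitraces on exact $C^*$-algebras are traces.}
C. R. Math. Rep. Acad. Sci. Canada {\bf 36} (2014), 67--92.

\bibitem{KT} E.~Kessinger and A.~S.~Toms,
{\itshape Subquadratic growth and uniform property $\Gamma$.}
Preprint, arXiv:2607.23817.

\bibitem{Lin} H.~Lin, {\itshape Strict comparison and stable rank one.}
J. Funct. Anal. {\bf 289} (2025), Paper No. 111065.

\bibitem{Lor} T.~A.~Loring,
{\itshape Lifting solutions to perturbing problems in $C^*$-algebras.}
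Fields Inst. Monogr. {\bf 8}, Amer. Math. Soc., 1997.

\bibitem{OAI1} OpenAI,
{\itshape Tracial projection methods and uniform property Gamma.}
Preprint, September 2026, github.com/openai/math.

\bibitem{OAI2} OpenAI,
{\itshape A counterexample to Kaplansky's quasitrace conjecture and failure of
tensor-product stable finiteness.}
Preprint, September 2026, github.com/openai/math.

\bibitem{Ped} G.~K.~Pedersen,
{\itshape $C^*$-algebras and their automorphism groups.} Academic Press, 1979.

\bibitem{RR} L.~Robert and M.~R{\o}rdam,
{\itshape Divisibility properties for $C^*$-algebras.}
Proc. Lond. Math. Soc. {\bf 106} (2013), 1330--1370.

\bibitem{T20} H.~Thiel,
{\itshape Ranks of operators in simple $C^*$-algebras with stable rank one.}
Comm. Math. Phys. {\bf 377} (2020), 37--76.

\bibitem{T26} H.~Thiel,
{\itshape Ranks of operators and pureness of $C^*$-algebras.}
Preprint, arXiv:2610.06761.

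\bibitem{Toms26} A.~S.~Toms,
{\itshape Schubert calculus and uniform property $\Gamma$.}
Preprint, arXiv:2606.12188.

\bibitem{Vac} A.~Vaccaro,
{\itshape Stable rank one, tracial local homogeneity and uniform property $\Gamma$.}
Preprint, arXiv:2604.24682.

\bibitem{Weh} F.~Wehrung, {\itshape Injective positively ordered monoids I.}
J. Pure Appl. Algebra {\bf 83} (1992), 43--82.

\bibitem{W12} W.~Winter,
{\itshape Nuclear dimension and $\mathcal Z$-stability of pure $C^*$-algebras.}
Invent. Math. {\bf 187} (2012), 259--342.

\bibitem{WZ} W.~Winter and J.~Zacharias,
{\itshape Completely positive maps of order zero.}
M\"unster J. Math. {\bf 2} (2009), 311--324.

\bibitem{Z91} S.~Zhang,
{\itshape Matricial structure and homotopy type of simple $C^*$-algebras with real
rank zero.} J. Operator Theory {\bf 26} (1991), 283--312.

\end{thebibliography}
\end{document}
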